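\documentclass[reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}

\title{Blocking measures and linear mixing for general particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particle systems on $\Z$ with at most $k$ particles per site and general bounded, finite range jump rates. We prove that if the steady states of such a system carry positive current, then it has blocking measures with exponential tails, and it reaches them in a time linear in the width of the initial state. We assume neither attractivity nor reversibility, and the rates may vary from site to site. The condition survives all small perturbations of the rates, and for attractive nearest neighbour systems it is also necessary. We verify it for every lattice gas in detailed balance with a non-zero field. Hence all of these gases, at any temperature, have a uniform spectral gap and mixing time of order $N$ on a segment of length $N$.
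\end{abstract}

\maketitle

\section{Introduction}

The Jacobi triple product can be read as the normalisation of a stationary distribution, namely the blocking measure of ASEP \cite{BB}. Such a measure lives on the countable set $\Omega$ of states that are empty far to the left and full far to the right. Bal\'azs, Fretwell and Jay \cite{BFJ} obtained further identities from the blocking measures of $0$-$1$-$2$ systems and of $k$-exclusion, and Jay and Lees \cite{JL} did the same for Ising chains. In each case an algebraic condition on the rates allows the measure to be written down. Two basic questions lie behind this programme. Which particle systems have blocking measures at all? How quickly do they reach them?

For exclusion with a finite range kernel of positive mean, existence was a problem of Liggett \cite{Lig}, solved by Bramson and Mountford \cite{BM} using attractivity and the hydrodynamic limit. Ferrari, Lebowitz and Speer \cite{FLS} gave a comparison theorem for rates that depend on the surrounding particles. They pointed out that for such rates it was not clear what necessary or sufficient condition one should even conjecture.

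On the second question, ASEP on a segment mixes in linear time \cite{BBHM,GPR}, with cutoff \cite{LL}, and uniform spectral gaps are known for related models with product measures \cite{CM}. Miracle and Streib \cite{MS} allow state dependent rates, provided that each individual exchange is biased forwards (see \cite{GLV} for permutations). These arguments use a monotone coupling, a product measure or a pointwise bias. An interacting gas generally has none of the three. For example, in the Ising chain in a weak field, a particle leaving the front of a cluster is pulled backwards.

In this paper we treat both questions together. The rates $c_{x,y}(\eta)$ for a jump from $x$ to $y$ are only required to be bounded and of finite range, with steps to the right neighbour bounded below (conditions (R1) and (R2) of Section \ref{sec:setup}). A \emph{steady state} is a translation invariant stationary measure that does not charge the empty or the full state. We allow it infinite total mass, so that a lone particle at a uniformly distributed site is an example. The system has \emph{positive current} if every steady state giving no mass to $\Omega$ carries a strictly positive current. Section \ref{sec:setup} makes this precise, including for rates that depend on an environment.

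The \emph{width} $\ell(\eta)$ of $\eta\in\Omega$ is the number of sites from its left most particle to its right most hole. For an interval $J\subseteq\Z$, finite or not, $\Omega_J$ consists of the states in $\Omega$ that are empty to the left of $J$ and full to the right of $J$. The process on $\Omega_J$ makes only the jumps inside $J$. It preserves the sets $\Omega_J^n$ on which $\mathcal N(\eta):=\sum_{x\ge1}(k-\eta_x)-\sum_{x\le0}\eta_x$ equals $n$.

\begin{thm}\label{main}
Suppose that a system has positive current. Then there are $C,\gamma>0$, independent of the environment and of $J$, such that the following hold.
\begin{enumerate}[(a)]
\item For all $\eta\in\Omega_J$ and $t\ge0$,
\begin{equation}\label{moment}
\E_\eta\big[e^{\gamma\ell(\eta(t))}\big]\le C+Ce^{C\ell(\eta)-\gamma t}.
\end{equation}
\item Each non-empty $\Omega_J^n$ carries a unique stationary distribution $\nu_J^n$. It satisfies $\nu_J^n(e^{\gamma\ell})\le C$ and
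\[\big\|\mathbb P_\eta(\eta(t)\in\cdot)-\nu^n_J\big\|_{TV}\le Ce^{C\ell(\eta)-\gamma t}\qquad\text{for all }\eta\in\Omega_J^n.\]
\item No stationary distribution of the process on $\Z$ has negative current. Those with zero current are exactly the mixtures of the empty state, the full state and the blocking measures $\nu_\Z^n$.
\item For each fixed range, all sufficiently small perturbations of the rates have positive current too.
\end{enumerate}
\end{thm}

The hypothesis can be checked without knowing the steady states. We do this for all systems in detailed balance with a field, and obtain the following.

\begin{thm}\label{mixing}
Fix $k,R,B$ and $0<q<1$. For $1\le x\le N$ let $U_x$ be any function on $\{0,\dots,k\}^{N}$ that depends only on the sites within distance $R$ of $x$ and satisfies $|U_x|\le B$. Take any rates on $\{1,\dots,N\}$ that satisfy \emph{(R1)} and \emph{(R2)} and are in detailed balance with the weight
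\[q^{-\sum_x x\eta_x}\,e^{-\sum_xU_x(\eta)}.\]
Then the chain with $m$ particles, $0<m<kN$, satisfies
\[\mathrm{gap}\ge \frac1C\qquad\text{and}\qquad \frac NC-C\le t_{\mathrm{mix}}\le CN,\]
where $C$ depends only on $k,R,B$ and $q$.
\end{thm}

Theorem \ref{main} is sharp for the class obtained from that of \cite{BFJ} by dropping the algebraic condition (B3).

\begin{thm}\label{converse}
An attractive nearest neighbour system satisfies \eqref{moment} on $\Z$, for some $C,\gamma>0$ and all environments, if and only if it has positive current.
\end{thm}

In Section \ref{sec:general} we turn positivity of the current into a pointwise inequality between local functions, by convex duality. We then sum this inequality against slowly varying exponential weights to get a Lyapunov function. Section \ref{sec:models} verifies the hypothesis for several models and proves Theorem \ref{mixing}. Section \ref{sec:attractive} proves Theorem \ref{converse}.

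Several ingredients have a history. Exponentials of the height function are used for ASEP in \cite{GPR,LL}. The duality step is in the spirit of Ma\~n\'e's lemma in ergodic optimisation, and its conclusion is a one sided analogue of the fluctuation-dissipation equation of Varadhan and Quastel. Infinite translation invariant measures appear in Swart's work on the contact process \cite{Sw}. Our entropy estimate adapts the method of Holley \cite{Ho} to such measures.

\section{Interacting particle systems with positive current}\label{sec:setup}

Let $X=\{0,\dots,k\}^\Z$, with empty state $\mathbf 0$, full state $\mathbf k$ and shift $(\tau\eta)_x=\eta_{x+1}$. Write $\eta^{x,y}$ for $\eta$ after a particle jumps from $x$ to $y$. A \emph{rate field} with parameters $R,B\ge1$ is a family of functions $c_{x,y}:X\to[0,B]$ such that:
\begin{enumerate}[(R1)]
\item $c_{x,y}(\eta)$ depends only on the sites in $[x-R,x+R]$, and vanishes unless $0<|x-y|\le R$, $\eta_x>0$ and $\eta_y<k$;
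\item $c_{x,x+1}(\eta)\ge1/B$ whenever $\eta_x>0$ and $\eta_{x+1}<k$.
\end{enumerate}

A \emph{system} consists of a compact metric space $\A$ of environments, a homeomorphism $\tau$ of $\A$, and rate fields $c^\alpha$ with common parameters. These depend continuously on $\alpha\in\A$ and satisfy $c^\alpha_{x+1,y+1}(\eta)=c^{\tau\alpha}_{x,y}(\tau\eta)$. For translation invariant rates $\A$ is a point. The environment does not evolve, and we usually leave it out of the notation.

A function on $\A\times X$ is \emph{local} if it is continuous and depends on finitely many of the $\eta_x$. We write $f_x=f\circ\tau^x$. The generator
\[Lf(\eta)=\sum_{x,y}c_{x,y}(\eta)\big(f(\eta^{x,y})-f(\eta)\big)\]
has semigroup $T_t$. In the graphical construction, up to any finite time, there are bonds arbitrarily far to the left and to the right across which no clock rings. Hence $\Omega$, its complement and each $\Omega^n=\Omega_\Z^n$ are preserved.

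We call the bond $(x,x+1)$ simply the bond $x$, and define
\[a_x=\I\{(\eta_x,\eta_{x+1})\ne(0,0),(k,k)\},\qquad d_x=\eta_{x+1}-\eta_x,\qquad j_x=\sum_{y\le x<z}(c_{y,z}-c_{z,y}).\]
The bond is \emph{active} if $a_x=1$. We drop the subscript when $x=0$. Since $L\eta_x=j_{x-1}-j_x$, the current $\pi(j_x)$ of a stationary distribution $\pi$ does not depend on $x$.

Let $\CC$ be the space of local functions that vanish at $\mathbf 0$ and $\mathbf k$. It contains $a$, $d$, $j$, the rates, and $Lf$ for every local $f$. If $f\in\CC$ depends on the sites in $[-r,r]$ then
\begin{equation}\label{dom}
|f|\le\|f\|_\infty\sum_{|x|\le r}a_x.
\end{equation}

\begin{define}
A \emph{steady state} is a shift invariant measure $\mu$ on $\A\times(X\setminus\{\mathbf 0,\mathbf k\})$ such that $0<\mu(a)<\infty$ and $\mu(Lf)=0$ for all $f\in\CC$. The system has \emph{positive current} if $\mu(j)>0$ for every steady state with $\mu(\Omega)=0$.
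\end{define}

Throughout, $C$ denotes a constant that may change from line to line.

\section{General $0$-$1$-$\dots$-$k$ systems with positive current}\label{sec:general}

\subsection{Decomposition of steady states}

For local $f$, changing $\eta_x$ changes $T_tf(\eta)$ by at most $C_fe^{Ct-|x|}$ (\cite{Lig}, Theorem I.3.9, with finite range rates). Applying \eqref{dom} to the rates and using $T_tf=f+\int_0^tLT_sf\,ds$, we get
\begin{equation}\label{cone}
|LT_tf|+|T_tf|\le C_fe^{Ct}\sum_xe^{-|x|}a_x\qquad\text{for }f\in\CC.
\end{equation}

\begin{lem}\label{steady}
Let $\mu$ be a steady state.
\begin{enumerate}[(a)]
\item $\mu(Lf)=0$ for every local $f$.
\item $\mu$ is invariant under $T_t$. Its restrictions to $\Omega$ and to $\Omega^c$ are steady states or zero.
\item If $\mu(\Omega^c)=0$ then $\mu(j)=0$ and $\mu(d)>0$. If $\mu(\Omega)=0$ then $\mu(d)\le0$.
\end{enumerate}
\end{lem}

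\begin{proof}
(a) Every local function differs from an element of $\CC$ by some $u(\alpha)+v(\alpha)\eta_0$. Since $v\cdot(\eta_0-\eta_x)\in\CC$,
\[n\,\mu(vL\eta_0)=\sum_{x=1}^n\mu(vL\eta_x)=\mu\big(v(j_0-j_n)\big).\]
This is bounded in $n$, so $\mu(vL\eta_0)=0$.

(b) Let $f\in\CC$ and $F=T_tf$. Let $\eta^{(n)}$ agree with $\eta$ on $[-n,n]$ and take the constant values $\eta_{-n}$ and $\eta_n$ on the two sides. The functions $F^{(n)}(\eta)=F(\eta^{(n)})$ lie in $\CC$ and obey the same oscillation bound as $F$, up to a constant. So $LF^{(n)}$ is dominated as in \eqref{cone}, and it converges pointwise to $LF$. Therefore $\mu(LT_tf)=0$, and integrating in $t$ gives $\mu(T_tf)=\mu(f)$. The two restrictions are then invariant as well, and \eqref{cone} allows us to differentiate at $t=0$.

(c) Suppose that $\mu(\Omega^c)=0$. Since $\mathcal N(\tau\eta)=\mathcal N(\eta)-k$, the set $D=\Omega^0\cup\dots\cup\Omega^{k-1}$ is a fundamental domain for the shift. Thus $\mu(f)=\sum_x\mu(f_x;D)$ for $f\in\CC$. Taking $f=a$ shows that $0<\mu(D)<\infty$, and taking $f=d$ gives $\mu(d)=k\mu(D)$. The restriction of $\mu$ to $D$ is stationary, so $\mu(j_x;D)$ does not depend on $x$. It is also summable in $x$, hence zero.

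Now suppose that $\mu(\Omega)=0$. On $\{a=1\}$, shifting to the next active bond (when there is one) preserves $\mu$ and turns $\eta_1$ into $\eta_0$. Hence
\[\mu(d)=\mu(\eta_1;\ 0\text{ is the last active bond})-\mu(\eta_0;\ 0\text{ is the first active bond}).\]
Since $\mu(a)<\infty$, shift invariance implies that almost every state with a first or a last active bond has only finitely many. So $\mu(d)=\mu(\eta_{+\infty}-\eta_{-\infty};\ 0\text{ is the first active bond})$. The integrand is positive only on $\Omega$.
\end{proof}

\subsection{A local inequality}

We use the following form of the Hahn-Banach theorem twice.

\begin{lem}\label{HB}
Let $\mathcal P$ be a convex cone in a real vector space $E$. Let $u\in\mathcal P$ be such that every $\varphi\in E$ has $tu-\varphi\in\mathcal P$ for some real $t$. Suppose that $\Lambda(\psi)>0$ for every linear functional $\Lambda$ with $\Lambda\ge0$ on $\mathcal P$ and $\Lambda(u)=1$. Then $\psi\in\mathcal P$.
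\end{lem}

\begin{proof}
Suppose that $\psi\notin\mathcal P$. Then $-u\notin\mathcal P$, so $p(\varphi)=\inf\{t:tu-\varphi\in\mathcal P\}$ is finite and sublinear, and $p(-\psi)\ge0$. Choose a linear $\Lambda\le p$ with $\Lambda(-\psi)=p(-\psi)$. Then $\Lambda\ge0$ on $\mathcal P$ and $\Lambda(u)=1$, but $\Lambda(\psi)\le0$.
\end{proof}

\begin{prop}\label{local}
A system has positive current if and only if there are $b,\delta>0$ and $f,g\in\CC$ such that, everywhere on $\A\times X$,
\begin{equation}\label{cert}
s:=j+bd+Lf+g_1-g\ \ge\ \delta a.
\end{equation}
\end{prop}

\begin{proof}
If \eqref{cert} holds, then a steady state with $\mu(\Omega)=0$ has $\mu(j)\ge\delta\mu(a)-b\mu(d)>0$ by Lemma \ref{steady}.

For the converse let $\mathcal P=\{\varphi+Lf+g_1-g:\ \varphi,f,g\in\CC,\ \varphi\ge0\}$. Each $a_x-a$ has the form $g_1-g$, so \eqref{dom} shows that Lemma \ref{HB} applies with $E=\CC$ and $u=a$. By the Riesz theorem, the functionals in that lemma are exactly the steady states with $\mu(a)=1$. They form a convex set, which is compact for pointwise convergence on $\CC$.

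If a steady state has $\mu(j)\le0$, then Lemma \ref{steady} and the hypothesis force $\mu(\Omega^c)=0$, and so $\mu(d)>0$. Thus the compact convex set of pairs $(\mu(j),\mu(d))$ misses the quadrant $(-\infty,0]^2$. Some linear form with non-negative coefficients is therefore positive on this set. By compactness we can take both coefficients positive. This gives $b,\delta>0$ such that $\mu(j+bd-\delta a)>0$ for all steady states. By Lemma \ref{HB}, $j+bd-\delta a\in\mathcal P$.
\end{proof}

\begin{remark}
Probability measures alone would only give \eqref{cert} up to an additive error, which would accumulate over long empty or full stretches. This is why we admit infinite mass.
\end{remark}

For the rest of this section we fix $b,\delta,f,g$ and $s$ as in \eqref{cert}.

\begin{proof}[Proof of Theorem \ref{main} (c) and (d)]
Let $\pi$ be stationary in a fixed environment. Summing the shifts of \eqref{cert} gives
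\begin{equation}\label{summed}
\delta\sum_{x=-n}^{n-1}\pi(a_x)\le2n\,\pi(j)+b\,\pi(\eta_n-\eta_{-n})+\pi(g_n-g_{-n}).
\end{equation}
Hence $\pi(j)\ge0$. If $\pi(j)=0$ then $\sum_x\pi(a_x)<\infty$. The restriction $\pi'$ of $\pi$ to $\Omega^c$ is stationary, and its current is $\lim_{x\to\infty}\pi'(j_x)=0$. Applying \eqref{summed} to $\pi'$ gives
\[\delta\sum_x\pi'(a_x)\le b\,\pi'(\eta_{+\infty}-\eta_{-\infty})\le0.\]
So $\pi'$ is carried by $\{\mathbf 0,\mathbf k\}$. Conversely a stationary distribution on $\Omega\cup\{\mathbf 0,\mathbf k\}$ has zero current, since $j_x\to0$ there. Together with part (b), proved below, this gives (c).

For (d), enlarge $R$ to the given range. Take as environments all pairs $(\alpha,c')$, where $c'$ is a rate field with parameters $R,2B$ that is uniformly within $\varepsilon$ of $c^\alpha$. By \eqref{dom}, replacing $c^\alpha$ by $c'$ changes $j+Lf$ by at most $C\varepsilon\sum_{|x|\le r}a_x$, with $C$ and $r$ independent of $\varepsilon$. This equals $C\varepsilon(2r+1)a$ plus a term that can be absorbed in $g_1-g$. So for small $\varepsilon$, \eqref{cert} holds for the new system with $\delta/2$ in place of $\delta$.
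\end{proof}

\subsection{Closed boundaries}

A closed boundary spoils \eqref{cert} at nearby bonds. We show that a further local function repairs this. Let $X^+$ be the set of states vanishing at all $x\le0$. Let $L^+$ and $j^+_x$ be the generator and currents when only jumps inside $[1,\infty)$ are kept. On $X^+$ define
\[\Xi=\sum_x\big(j_x-j_x^++(L-L^+)f_x\big),\qquad \sigma_M=\sum_{x\le M}s_x.\]
Both are local functions vanishing at $\mathbf 0$.

\begin{lem}\label{wall}
There are $0<\theta<1$, an integer $M$ and a local function $\varphi$ on $\A\times X^+$, vanishing at $\mathbf 0$, such that
\[\Xi+L^+\varphi\le(1-\theta)\sigma_M.\]
\end{lem}

\begin{proof}
We first show that, in any environment, every state with $m$ particles is transient for $L^+$, where $1\le m<\infty$. Let $z$ be the left most occupied site and $P_x=\sum_{y\le x}\eta_y$. For $0<\lambda<1$ put
\[F=\sum_xe^{-\lambda x}(P_x-f_x).\]
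We have $LP_x=-j_x$ and $s_{z-1}\ge\delta$. Summation by parts in \eqref{cert} gives
\[LF=-\sum_xe^{-\lambda x}s_x+(e^\lambda-1)\sum_xe^{-\lambda x}(b\eta_x+g_x)\le(-\delta+Cm\lambda)e^{-\lambda z}.\]
Also $(\lambda^{-1}-Cm)e^{-\lambda z}\le F\le Cm\lambda^{-1}e^{-\lambda z}$. So for small $\lambda$, $F$ is a positive supermartingale for the process on $\Z$. If $z$ starts large enough, then with probability at least $\frac12$ it always exceeds $R$, and the boundary is never felt. By (R2) the particles can be moved arbitrarily far to the right. The same bound then shows that with positive probability they never return, which proves transience.

Now let $\pi$ be a stationary distribution for $L^+$ on $\A\times X^+$. For large $M$,
\[\sigma_M-\Xi=\sum_{x\le M}(j_x^++L^+f_x)+b\eta_{M+1}+g_{M+1}.\]
The sum on the right has mean zero, because $j_x^+=-L^+P_x$. Hence $\pi(\sigma_\infty)<\infty$, and there are almost surely finitely many active bonds. By transience, $\pi$ is carried by $\Omega\cup\{\mathbf 0\}$. Letting $M\to\infty$ gives
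\[\pi(\sigma_\infty)-\pi(\Xi)=bk\,\pi(\Omega),\qquad\text{and so}\qquad\pi(\sigma_\infty)\le(\|\Xi\|_\infty+bk)\,\pi(\Omega).\]
Therefore $\pi(\Xi)\le(1-2\theta)\pi(\sigma_\infty)$, where $2\theta=bk/(\|\Xi\|_\infty+bk+1)$.

The stationary distributions form a compact set and $\sigma_M$ increases with $M$. So there is one $M$ such that $\pi\big((1-2\theta)\sigma_M-\Xi+\theta\delta\big)>0$ for all of them. Apply Lemma \ref{HB} to the local functions on $\A\times X^+$, with $u=1$ and $\mathcal P=\{\psi+L^+\varphi:\psi\ge0\}$. We obtain a local $\varphi$ with
\[\Xi+L^+\varphi\le(1-2\theta)\sigma_M+\theta\delta.\]
Subtracting a function of $\alpha$, we may assume that $\varphi$ vanishes at $\mathbf 0$. Increase $M$ so that the left side depends only on sites up to $M$. If these sites are all empty then the left side is $0$. Otherwise $\sigma_M\ge\delta$. The claim follows in both cases.
\end{proof}

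The map $\eta_x\mapsto k-\eta_{1-x}$ turns a system into another system, of range at most $2R$. It sends $a_x,d_x,j_x$ to $a_{-x},d_{-x},j_{-x}$, so it preserves the form of \eqref{cert}. Lemma \ref{wall} therefore also holds at a right boundary.

\subsection{A weighted area}

For $\eta\in\Omega$ and $0<\lambda\le1/k$ define
\[P_x=\sum_{y\le x}\eta_y,\qquad Q_x=\sum_{y>x}(k-\eta_y),\qquad H_x=P_x+Q_x,\qquad w_x=e^{\lambda H_x}.\]
Then $H_x-H_{x-1}=2\eta_x-k$. A jump to the right across the bond $x$ lowers $H_x$ by $2$, and $P_x-Q_x$ is conserved. Put
\[W=\sum_x\big(w_x-e^{\lambda|P_x-Q_x|}\big)=\sum_xw_x\big(1-e^{-2\lambda(P_x\wedge Q_x)}\big),\qquad S=\sum_xw_xa_x,\]
and let $w_*$ be the smallest weight of an active bond. Until $\lambda$ is fixed, constants do not depend on it.

\begin{lem}\label{geometry}
\begin{enumerate}[(a)]
\item $e^{\lambda k\ell/2}\le S\le(\ell+1)e^{\lambda k\ell}$ and $W\le CS/\lambda$.
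\item $\sum_xw_xd_x\le kw_*+C\lambda S$.
\item For fixed $\lambda$, $w_*/S\to0$ uniformly as $\ell\to\infty$.
\item If $K\ge1$ is an integer, $\lambda\le1/(kK^2)$ and $\ell>K^2$, then $W\ge K\lambda S/13$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_1<\dots<x_h$ be the active bonds, so that $\ell=x_h-x_1$, and write $u_i=w_{x_i}$. The state takes a constant value $v_i$ on the sites in $(x_i,x_{i+1}]$. If $0<v_i<k$ then $x_{i+1}=x_i+1$. Otherwise $H$ is linear on $[x_i,x_{i+1}]$, with slope $-k$ if $v_i=0$ and slope $k$ if $v_i=k$. The non-zero terms of $W$ are those with $x_1<x<x_h$.

(a) We have $H_{x_1}+H_{x_h}=k\ell$ and $H_{x_i}\le k\ell$, which gives the bounds on $S$. The bound on $W$ follows by summing geometric series between consecutive active bonds.

(b) Let $u_{i_*}=w_*$. Summation by parts gives
\[\sum_xw_xd_x=kw_*+\sum_{i<i_*}v_i(u_i-u_{i+1})+\sum_{i_*\le i<h}(k-v_i)(u_{i+1}-u_i).\]
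The terms with $v_i\in\{0,k\}$ are non-positive. The others are at most $C\lambda u_i$.

(c) We have $S/w_*\ge h$. We also have $S/w_*\ge e^{\lambda k(x_{i+1}-x_i)}$ whenever $x_{i+1}-x_i\ge2$. If $\ell$ is large then one of these bounds is large.

(d) Each active bond has a non-empty endpoint and a non-full endpoint. So if $K<i\le h-K$ then $P_{x_i}\wedge Q_{x_i}\ge K/2$, and the bond $x_i$ contributes at least $\lambda Ku_i/2$ to $W$. These $u_i$ therefore sum to at most $2W/(\lambda K)$.

For any $i$ there are $K^2$ bonds in $(x_1,x_h)$ within distance $K^2$ of $x_i$. Each contributes at least $\lambda u_i/(2e)$ to $W$. So the remaining $u_i$, of which there are at most $2K$, sum to at most $4eW/(\lambda K)$. Finally $2+4e<13$.
\end{proof}

Let $L_J$ and $j^J_x$ be the generator and currents on $\Omega_J$. Let $\partial$ run over the boundary bonds of $J$, of which there are at most two. Write $\Xi_\partial$ and $\varphi_\partial$ for the functions of Lemma \ref{wall}, placed at $\partial$. Our Lyapunov function is
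\[V=W-2\lambda\sum_xw_xf_x+2\lambda\sum_\partial w_\partial\varphi_\partial.\]

\begin{prop}\label{lyap}
There are $\lambda,\gamma,C_0,C>0$, independent of $J$ and of the environment, such that $\tilde V=V+C_0$ satisfies
\[S/C\le\tilde V\le CS\qquad\text{and}\qquad L_J\tilde V\le-\gamma\tilde V+C\qquad\text{on }\Omega_J.\]
\end{prop}

\begin{proof}
Weights at bounded distance from each other differ by a factor $1+O(\lambda)$. By \eqref{dom}, every $\psi\in\CC$ satisfies $\sum_xw_x|\psi_x|\le C_\psi S$. Also $\varphi_\partial$ vanishes unless there is an active bond near $\partial$. Hence
\begin{equation}\label{VW}
|V-W|\le C\lambda S.
\end{equation}

Suppose first that $\ell$ is large. Since $\ell\le|J|$, the two boundaries are then too far apart to interact. We have
\[L_Jw_x=-2\lambda w_xj^J_x+O(\lambda^2)w_xA_x,\qquad L_J(w_xf_x)=w_xL_Jf_x+O(\lambda)w_xA_x,\]
where $A_x$ is the number of active bonds within a bounded distance of $x$. The weights $w_\partial$ are conserved. Therefore
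\begin{align*}
\frac{L_JV}{2\lambda}&=-\sum_xw_x(j^J_x+L_Jf_x)+\sum_\partial w_\partial L_J\varphi_\partial+O(\lambda S)\\
&=-\sum_xw_x(j_x+Lf_x)+\sum_\partial w_\partial(\Xi_\partial+L_J\varphi_\partial)+O(\lambda S)\\
&=-\sum_xw_xs_x+b\sum_xw_xd_x+\sum_\partial w_\partial(\Xi_\partial+L_J\varphi_\partial)+O(\lambda S).
\end{align*}
The last step uses $\sum_xw_x(g_{x+1}-g_x)=\sum_x(w_{x-1}-w_x)g_x=O(\lambda S)$.

By Lemma \ref{wall}, the sum over $\partial$ is at most $(1-\theta)\sum_xw_xs_x+O(\lambda S)$. Using $s_x\ge\delta a_x$ and Lemma \ref{geometry}(b), we arrive at
\[\frac{L_JV}{2\lambda}\le-(\theta\delta-C\lambda)S+bkw_*.\]
Choose $K$ with $K/13$ exceeding the constant in \eqref{VW} by at least $1$. Then fix $\lambda\le1/(kK^2)$ so small that $C\lambda\le\theta\delta/4$ in the last display. By Lemma \ref{geometry} there is an $\ell_0$ such that, whenever $\ell\ge\ell_0$,
\[L_JV\le-\lambda\theta\delta S\qquad\text{and}\qquad\lambda S\le V\le CS/\lambda.\]
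When $\ell<\ell_0$, the quantities $S$, $|V|$ and $|L_JV|$ are bounded, uniformly in $J$ and the environment. The result follows on taking $C_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (a) and (b)]
Proposition \ref{lyap}, with Dynkin's formula and Fatou's lemma, gives $\E_\eta[\tilde V(\eta(t))]\le e^{-\gamma t}\tilde V(\eta)+C$. Part (a) follows from Lemma \ref{geometry}(a), after decreasing $\gamma$.

Each non-empty $\Omega_J^n$ has one ground state, the state with $\ell\le1$. Every other state allows a nearest neighbour jump to the right, and a state of bounded width reaches the ground state after a bounded number of these. So by (R2), for every $K$ there is an $\varepsilon_K>0$ such that, from any state with $\tilde V\le K$, the process is in the ground state at time $1$ with probability at least $\varepsilon_K$.

Harris' theorem \cite{HM} states that under this drift condition and this minorisation there is a unique stationary distribution, and that the total variation distance to it after $t$ steps is at most $C(1+\tilde V(\eta))e^{-\gamma' t}$. The constants depend only on those in the two conditions. Letting $t\to\infty$ in (a) gives the moment bound, which completes (b).
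\end{proof}

\begin{remark}
If $\nu^n_J$ is reversible then its spectral gap is at least $\gamma$. Indeed (b) shows that the spectral measure of each centred indicator of a state is supported in $[\gamma,\infty)$.
\end{remark}

\section{Specialising to certain models}\label{sec:models}

\subsection{An entropy estimate}

Fix a steady state $\mu$ and a large $n$. Let $\kappa$ be the marginal on $\A$ of $\mu$ restricted to the event that some bond in $[-2R,n+2R]$ is active. Its total mass is at most $Cn$.

Let $\xi$ denote a pattern on the sites $[1,n]$. We call it \emph{frozen} if it is all empty or all full. For a jump $e=(x,y)$ with an endpoint in $[1,n]$, let $\xi^e$ be the pattern after the jump. Let $F_e(\xi)$ be the density, with respect to $\kappa$, of the marginal of $c_e\,\I\{\eta|_{[1,n]}=\xi\}\,\mu$. If $\xi$ is not frozen, define $p(\xi)$ in the same way without the factor $c_e$. If $\xi$ is frozen, put $p(\xi)=1$. Then $F_e(\xi)\le Bp(\xi)$ and $\sum_\xi p(\xi)\le3$.

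Call $e$ \emph{interior} if $x,y\in(R,n-R]$. In that case $F_e(\xi)=c_e(\xi)p(\xi)$, and $\xi^e$ is not frozen.

\begin{lem}\label{entropy}
\[\int\sum_{e\text{ interior}}\ \sum_\xi F_e(\xi)\log\frac{p(\xi)}{p(\xi^e)}\,d\kappa\le C\log n.\]
\end{lem}

\begin{proof}
If $\xi$ is not frozen then $v(\alpha)\I\{\eta|_{[1,n]}=\xi\}\in\CC$ for every continuous $v$. So, $\kappa$-almost everywhere, the total flow $F$ into $\xi$ equals the total flow out of $\xi$. Both vanish if $p(\xi)=0$. Multiply by $\log p(\xi)$ and sum, noting that $\log p=0$ at frozen patterns. This gives
\[\sum_e\sum_\xi F_e(\xi)\log\frac{p(\xi)}{p(\xi^e)}=0.\]
There are boundedly many jumps that are not interior. Since $\log u\le\log n+u/n$, each satisfies
\[\sum_\xi F_e(\xi)\log\frac{p(\xi^e)}{p(\xi)}\le\log n\sum_\xi F_e(\xi)+\frac{3B}{n}.\]
The integral of the right side is at most $\mu(c_e)\log n+C$.
\end{proof}

\subsection{Detailed balance with a field}

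\begin{prop}\label{field}
Suppose that there are $0<q<1$ and a local function $U$ such that, whenever $\eta_x>0$ and $\eta_y<k$,
\begin{equation}\label{db}
c_{y,x}(\eta^{x,y})=c_{x,y}(\eta)\,q^{y-x}\exp\Big(\sum_z\big(U_z(\eta^{x,y})-U_z(\eta)\big)\Big).
\end{equation}
Then the system has positive current.
\end{prop}

\begin{proof}
Let $\mu$ be a steady state with $\mu(j)\le0$. We show that it is carried by $\Omega$. Write $\bar e$ for the reverse of the jump $e$. By \eqref{db}, shift invariance and Lemma \ref{steady}(a),
\[\sum_{e\text{ interior}}\mu\Big(c_e\log\frac{c_e(\eta)}{c_{\bar e}(\eta^e)}\Big)=n\big(\mu(j)\log(1/q)-\mu(LU)\big)+O(1)\le C.\]
Add this to Lemma \ref{entropy} and pair each jump with its reverse. We get
\[\int\sum_{e\text{ interior}}\sum_\xi\big(F_e(\xi)-F_{\bar e}(\xi^e)\big)\log\frac{F_e(\xi)}{F_{\bar e}(\xi^e)}\,d\kappa\le C\log n,\]
where every term is non-negative.

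For a local $\psi$ let $\beta=\mu(c_{0,1}\psi)-\mu\big(c_{1,0}(\eta)\psi(\eta^{1,0})\big)$. For all but boundedly many interior jumps $e=(x,x+1)$, shift invariance gives
\[\beta=\int\sum_\xi\psi_x(\xi)\big(F_e(\xi)-F_{\bar e}(\xi^e)\big)\,d\kappa.\]
Since $(u-v)\log(u/v)\ge(u-v)^2/(u+v)$, the Cauchy-Schwarz inequality yields $(n-C)\beta^2\le C\log n$. Hence $\beta=0$. So $\mu$ satisfies detailed balance for nearest neighbour jumps.

These jumps have positive rates in both directions, and they connect any two patterns on $[x,y]$ with the same number of particles. The ratios in \eqref{db} telescope along such a path. The exponential in \eqref{db} is bounded uniformly in $x$ and $y$. Therefore, for all $x<y$,
\[\mu(\eta_x>0,\ \eta_y<k)\le Cq^{y-x}\mu(\eta_x<k,\ \eta_y>0)\le Cq^{y-x}(y-x)\mu(a).\]
By Borel-Cantelli, $\mu$-almost everywhere each hole has finitely many particles to its left, and each particle has finitely many holes to its right. A state other than $\mathbf 0$ and $\mathbf k$ has both a particle and a hole, so it then lies in $\Omega$.
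\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
Put $U_x=0$ outside $[1,N]$. On each bond not contained in $[1,N]$, give the allowed right jumps rate $1$ and define the left rates by \eqref{db}. This extends the chain to a rate field on $\Z$, with parameters $R',B'$ depending only on $R$ and $B$.

Let $\A$ be the set of all pairs $(c,(U_x)_{x\in\Z})$ satisfying \eqref{db}, where $c$ has parameters $R',B'$ and the $U_x$ have range $R$ and are bounded by $B$. This set is shift invariant and compact in the product topology. So it defines a single system, which has positive current by Proposition \ref{field}. Theorem \ref{main}(b) with $J=[1,N]$ gives the gap and the upper bound, since $\ell\le N$.

For the lower bound, start with the particles packed to the left, so that $\ell=N$. The width can decrease only by a jump from the left most occupied site or into the right most non-full site. Such jumps have total rate at most $4RB$ and reduce $\ell$ by at most $2R$. Hence $\E[(N-\ell(\eta(t)))^+]\le8R^2Bt$. In equilibrium $\ell\le C$ with probability at least $\frac9{10}$, and the bound follows.
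\end{proof}

The non-degenerate $0$-$1$-$2$ systems and the $k$-exclusion processes of \cite{BFJ} satisfy \eqref{db} with a single site function $U$. So all of them have a spectral gap, and so do their stood up processes. For instance, from $\eta\in\Omega^0$ a $0$-$1$-$2$ system is in its even ground state at time $t$ with probability
\[\frac1{S_{\mathrm{even}}}+O\big(e^{C\ell(\eta)-\gamma t}\big),\]
where $S_{\mathrm{even}}$ is the normalising factor in their Jacobi style identity. By Theorem \ref{main}(d), the blocking measures persist under small perturbations, even those that destroy both attractivity and reversibility.

Theorem \ref{mixing} also covers Kawasaki dynamics in a cylinder $\{1,\dots,N\}\times\{1,\dots,r\}^{D}$ of fixed cross section, with a field along the first axis. To see this, number the sites along a path that sweeps successive cross sections in alternating directions. The field becomes linear in this numbering, up to a bounded single site term.

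\subsection{Finite range exclusion}

Reversibility is not needed for the entropy estimate to be useful.

\begin{prop}
Let $k=1$ and $c_{x,y}=\omega(y-x)\eta_x(1-\eta_y)$, where $\omega$ has finite range, $\omega(1)>0$ and $v=\sum_zz\,\omega(z)>0$. Then the system has positive current.
\end{prop}

\begin{proof}
Let $\mu$ be a steady state with $\mu(\Omega)=0$. Insert $u\log(u/u')\ge(\sqrt u-\sqrt{u'})^2+u-u'$ into Lemma \ref{entropy}. The linear terms sum to
\[\sum_{(x,y)\text{ interior}}\omega(y-x)\,\mu(\eta_x-\eta_y)=-nv\,\mu(d)+O(1)\ge-C,\]
by Lemma \ref{steady}(c). So the squared terms sum to at most $C\log n$. The Cauchy-Schwarz argument of Proposition \ref{field} shows that $\mu$ is invariant under exchanges of neighbouring sites. Hence $\mu(\eta_0(1-\eta_z))=\mu(a)/2$ for all $z\ne0$, and $\mu(j)=v\mu(a)/2>0$.
\end{proof}

Existence of blocking measures for these kernels is the theorem of \cite{BM}. Theorem \ref{main} recovers it without hydrodynamics, and extends it to all nearby state dependent and site dependent rates.

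\section{Attractive nearest neighbour systems}\label{sec:attractive}

We now assume that only nearest neighbour jumps occur, with rates across the bond $x$ depending on the state only through $(\eta_x,\eta_{x+1})$. Attractivity means that $c_{x,x+1}$ is non-decreasing in $\eta_x$ and non-increasing in $\eta_{x+1}$, and that the opposite holds for $c_{x+1,x}$.

Any state in $X$ has a height function $H$, defined up to a constant by $H_x-H_{x-1}=2\eta_x-k$. Suppose that $H\le\hat H$, with even differences, and that $H_x=\hat H_x$. Then $\hat\eta_x\le\eta_x$ and $\hat\eta_{x+1}\ge\eta_{x+1}$. So $H_x$ falls at least as fast as $\hat H_x$ and rises no faster. The basic coupling therefore preserves $H\le\hat H$.

\begin{proof}[Proof of Theorem \ref{converse}]
One direction is Theorem \ref{main}(a). For the other, assume \eqref{moment} on $\Z$ and let $\mu$ be a steady state with $\mu(\Omega)=0$. Given $\eta$ and $n$, let $\hat\eta$ agree with $\eta$ on $(-n,n]$, and be empty to the left and full to the right. Then $\ell(\hat\eta)\le2n$, and $H\le\hat H$ if the heights agree at the bond $0$. Take $t=C_1n$, with $C_1$ so large that \eqref{moment} bounds $\E[e^{\gamma\ell(\hat\eta(t))}]$ uniformly in $n$.

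Put $P=P_0(\hat\eta)$, $Q=Q_0(\hat\eta)$ and $Z=(P_0\wedge Q_0)(\hat\eta(t))$. The net number of jumps of $\hat\eta$ across the bond $0$ by time $t$ is $P\wedge Q-Z$. If $Z>0$ then $2Z+|P-Q|\le k\,\ell(\hat\eta(t))$. Hence $\E[Z]\le Ce^{-\gamma'|P-Q|}$ for some $\gamma'>0$. By the coupling, the mean net number of jumps of $\eta$, which is $\Phi=\int_0^tT_sj\,ds$, satisfies
\[\Phi\ge P\wedge Q-Ce^{-\gamma'|P-Q|}\ge\tfrac12(P\wedge Q)-C'e^{-\gamma'(P+Q)}.\]

Let $\rho$ be the distance from $0$ to the nearest active bond of $\eta$. Then $P+Q\ge\rho\wedge n$, and $\mu(\rho=i)\le2\mu(a)$ for each $i$. So the last term above has bounded integral over $\{\rho\le n^2\}$. On $\{\rho>n^2\}$ we have $P\wedge Q=0$, and the integral of $|\Phi|$ is bounded by \eqref{cone}. Lemma \ref{steady}(b) now gives
\[t\,\mu(j)=\mu(\Phi)\ge\tfrac12\mu(P\wedge Q)-C.\]

It remains to show that $\mu(P\wedge Q)\to\infty$ with $n$. Since $\mu(\Omega)=0$, we may assume by symmetry that $\mu$ charges the shift invariant event $G$ that there are infinitely many particles to the left of the origin. On $G$ the limit of $P\wedge Q$ is $\sum_{y>0}(k-\eta_y)$. As $\mu$ does not charge $\mathbf k$, the integral $\mu(k-\eta_y;G)$ is positive, and it does not depend on $y$. Monotone convergence finishes the proof.
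\end{proof}

We end with three questions that our method leaves open. The constants come from compactness, so we do not know how they behave as $q\to1$. Is the gap in Theorem \ref{mixing} always at least of order $(1-q)^2$, as it is for ASEP? Do the translation invariant chains in that theorem have cutoff? Finally, can a system that is not attractive satisfy \eqref{moment} and still have a steady state with negative current?

\end{document}
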